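\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\card}{card}
\newcommand{\HOrd}[1]{\mathrm{H}^{#1}\!\Ord}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Oc}{\mathcal{O}}
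\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Vb}{\mathbf{V}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cb}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}

\title{Derived ordinary parts and local-global compatibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider a Hecke eigenspace in the $p$-adic or mod $p$ completed cohomology of a definite unitary group, with $p$ odd and totally split. Assume that its Galois representation is absolutely irreducible, and upper triangular and generic above $p$. We prove that its largest subrepresentation built from constituents of principal series is a direct sum of copies of the representation $\Pi(\rho)^\ord$ of Breuil and Herzig. This establishes their local-global conjecture for every such eigensystem which is ordinary in the sense of Hida, in particular for every classical $p$-adic one. We use no modularity lifting theorem and no Taylor--Wiles hypothesis. The proof compares an upper bound, given by Hauseux's computation of derived ordinary parts along the Bruhat filtration, with a lower bound obtained from the infinitesimal neighbourhoods of the eigenspace.
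\end{abstract}

\tableofcontents

\section{Introduction}

For $n \geq 3$, the main candidates for a $p$-adic Langlands correspondence for $\GL_n(\Qp)$ are the Hecke eigenspaces in completed cohomology, and little is known about their structure. Breuil and Herzig (\cite{BH}) singled out a piece of them which should be computable. To a generic upper triangular local Galois representation $\rho$ they attached an explicit successive extension of principal series $\Pi(\rho)^\ord$. They conjectured that, up to a multiplicity, it is the largest subrepresentation of the eigenspace that can be built from principal series.

Hauseux (\cite{Ha1,Ha2}) determined extensions between parabolically induced representations by filtering them along the Bruhat decomposition and computing Emerton's derived ordinary parts cell by cell. His results are local. In this article, we apply the same computation to the global conjecture.

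\subsection*{Presentation of the main results}

Let $F/F^+$ be a CM extension, unramified at all finite places. Let $\Gb/F^+$ be a unitary group in $n \geq 2$ variables for $F/F^+$, compact at infinity and quasi-split at all finite places. Let $p$ be an odd prime which splits completely in $F$. We choose a place $\tilde v$ of $F$ above each place $v \mid p$ of $F^+$, so that
\[ G := \Gb(F^+ \otimes \Qp) = \prod_{v \mid p} \GL_n(\Qp). \]
Let $B = TU$ be the upper triangular Borel subgroup of $G$ and $W$ be the Weyl group.

Let $E/\Qp$ be a finite extension whose residue field $k$ has at least $n$ elements, and let $\kappa$ be either $E$ or $k$. We fix a sufficiently small tame level $K^p$ and we let $\Pi$ be the space of continuous functions
\[ \Gb(F^+) \backslash \Gb(\mathbb{A}_{F^+}^\infty) / K^p \to \kappa. \]
Let $r : \Gal(\overline F/F) \to \GL_n(\kappa)$ be continuous and absolutely irreducible, with Hecke eigenspace $\Pi[\pf] \neq 0$. We assume that each restriction $\rho_v$ of $r$ at $\tilde v$ is upper triangular, and that its diagonal characters $\psi_{v,1},\dots,\psi_{v,n}$ are \emph{generic}:
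\[ \psi_{v,i}\psi_{v,j}^{-1} \notin \{1,\eps,\eps^{-1}\} \quad \text{for } i \neq j, \]
where $\eps$ is the cyclotomic character. When $\kappa=E$, nothing is assumed modulo $p$.

We put $\rho := (\rho_v)_v$ and we write $\Pi(\rho)^\ord$ for the completed tensor product of the representations $\Pi(\rho_v)^\ord \otimes (\eps^{n-1}\circ\det)$ of \cite{BH} (see §~\ref{ssec:BH}). Let $\Pi[\pf]^\ord$ be the closure of the sum of the closed subrepresentations of $\Pi[\pf]$ of finite length whose constituents are subquotients of principal series (unitary and continuous if $\kappa=E$, smooth if $\kappa=k$).

\begin{conj}[{\cite[§~4.2]{BH}}] \label{conj}
We have $\Pi[\pf]^\ord \cong (\Pi(\rho)^\ord)^{\oplus d}$ for some integer $d \geq 1$.
\end{conj}

We prove all of this statement except the positivity of $d$.

\begin{theo}[Theorem \ref{theo:main}] \label{intro:main}
We have $\Pi[\pf]^\ord \cong (\Pi(\rho)^\ord)^{\oplus d}$ for some integer $d \geq 0$.
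\end{theo}

\begin{coro}[Corollary \ref{coro:main}]
Conjecture \ref{conj} holds if and only if $\Ord_B \Pi[\pf] \neq 0$, i.e. $\pf$ is ordinary in the sense of Hida. In particular, it holds when $\kappa=E$ and $r$ is attached to an automorphic representation of $\Gb$ of tame level $K^p$.
\end{coro}

For an arbitrary non-classical or mod $p$ eigensystem, we do not prove that $\Ord_B \Pi[\pf] \neq 0$. The hypotheses on $F/F^+$ and $\Gb$ at the finite places serve only to quote Theorem \ref{theo:Gal}.

One step of the proof is a theorem on companion forms. Each $w \in W$ gives an ordering of the $\psi_{v,i}$ and a character $\chi_w$ of $T$. Let $W_\rho$ be the set of orderings which come from flags of subrepresentations of the $\rho_v$.

\begin{theo}[Theorem \ref{theo:comp}] \label{intro:comp}
We have $\Ord_B \Pi[\pf] \cong \bigoplus_{w \in W_\rho} \chi_w^{\oplus d}$ with $d$ independent of $w$.
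\end{theo}

The closest earlier results known to us are the following.
For $\kappa=k$ and $\pf$ ordinary, under Taylor--Wiles hypotheses and a stronger genericity condition, \cite[§~4.4]{BH} gives an essential embedding into $\Pi[\pf]^\ord$ of the indecomposable summands of $\Pi(\rho)^\ord$, each with some positive multiplicity. It relies on the companion forms of Gee and Geraghty (\cite{GG}). Enns (\cite{En}) showed by patching that these multiplicities agree at a well-chosen tame level.
For $\kappa=E$, there are embedding results in \cite[§~4.4]{BH}, in \cite{BCh} for $n=3$, and in \cite{BH2} for crystalline $\rho$ under Taylor--Wiles hypotheses.
For modular curves, the analogous questions are treated in \cite{BE,Em3}.
Theorem \ref{intro:main} adds two things for all $n$: the embedding is onto $\Pi[\pf]^\ord$, and the multiplicities agree at every sufficiently small tame level, with no hypothesis on the image of $r$ beyond absolute irreducibility.

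\subsection*{Strategy of proof and methods used}

\subsubsection*{Bruhat filtrations and an upper bound}

By \cite{Ha2}, each Bruhat cell of codimension one contributes a single character to $\HOrd{1}_B$ of a principal series. We deduce that $\chi_u$ occurs in $\HOrd{1}_B \Pi(\rho)^\ord$ at most once for each simple root, and not at all if $u \notin W_\rho$ (Proposition \ref{prop:upper}). The second statement is close to the characterisation of $\Pi(\rho)^\ord$ in \cite{Ha1}.

\subsubsection*{Levi subgroups of rank one and a lower bound}

Let $\alpha$ be a simple root and $P_\alpha$ be the corresponding parabolic subgroup. As in \cite{BCh,BD}, we study $\Ord_{P_\alpha}\Pi$ through $\GL_2(\Qp)$. Colmez's functor turns its principal series part near $\pf$ into a Galois module $M \oplus M'$. A density argument in the style of \cite{Em3,Pa2,CDP} shows that it is a module over a generalised matrix algebra (\cite{BC}). This gives operators $\cb : M \to M'$ and $\bb : M' \to M$ with $\bb\cb = bc$, where $b$ and $c$ are two matrix entries of the Hecke-valued deformation of $r$.

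The vanishing of $\HOrd{1}$ on $\Ord_{P_\alpha}\Pi$ makes $\bb$ and $\cb$ surjective, and Hida theory shows that $b$ kills $\ker\bb$ and $c$ kills $\ker\cb$. These facts force $M \cong M'$, with $\bb=b$ and $\cb=c$ (Proposition \ref{prop:rank1}). Theorem \ref{intro:comp} follows. Moreover, dividing by $c$ produces $d$ classes in $\HOrd{1}_B$ of $(\Pi(\rho)^\ord)^{\oplus d}$ for each $\alpha$, and all these classes remain independent in $\HOrd{1}_B\Pi[\pf]$. They exhaust the upper bound, so that no further principal series can occur.

\subsection*{Notation and terminology}

We write $\Oc$ for the ring of integers of $E$, $\varpi$ for a uniformiser, $\Gamma$ for $\Gal(\overline{\mathbb{Q}}_p/\Qp)$ and $\Wc \subset \Gamma$ for the Weil group. Class field theory sends $p$ to a geometric Frobenius, and $\eps$ has Hodge--Tate weight $-1$. Over $E$, subrepresentations are closed and irreducibility is topological.

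The set $\Delta$ of simple roots consists of the pairs $\alpha=(v,i)$ with $1 \leq i < n$. We omit $v$ when it is fixed. For $J \subseteq \Delta$, we write $P_J$ and $L_J$ for the standard parabolic and Levi subgroups. We call $J$ \emph{orthogonal} if no two of its elements are adjacent, and we then put $s_J := \prod_{\alpha \in J}s_\alpha$. For a standard parabolic subgroup $P=LN$, we write $P^-$ for its opposite, $Z_L$ for the centre of $L$, and $L_0 := L(\Zp)$. The dot action of $W$ on characters of $T$ is given by $s_\alpha \cdot \chi := s_\alpha(\chi)(\eps^{-1}\circ\alpha)$. We write $A_\mu$ for the irreducible algebraic representation of highest weight $\mu$.

For $M \in \{E,k,E/\Oc\}$, let $S(M)$ be the space of continuous $M$-valued functions on $\Gb(F^+) \backslash \Gb(\mathbb{A}_{F^+}^\infty)/K^p$, so that $\Pi=S(\kappa)$. `Sufficiently small' means that $G_0$ acts freely on this double quotient. Let $\TT$ be the completed Hecke $\Oc$-algebra generated by the usual operators at the split places outside a finite set containing $p$ and the bad places. We view $\pf$ as a maximal ideal of $\TT\otimes_\Oc\kappa$.

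If the $l$-th standard spherical operator of $\GL_m$ over a local field with $q$ residues has eigenvalue $a_l$, the \emph{Hecke polynomial} is $\sum_{l=0}^m(-1)^l q^{l(l-1)/2}a_lZ^{m-l}$. Away from $p$, it is matched with the characteristic polynomial of a geometric Frobenius.

\numberwithin{theo}{subsection}

\section{Derived ordinary parts of principal series}

This section is local. We recall Hauseux's computation in §~\ref{ssec:HOrd} and derive the upper bound from it in §~\ref{ssec:BH}. The constituents of the principal series which do not occur in $\Pi(\rho)^\ord$ are dealt with in §~\ref{ssec:other}.

\subsection{Functors and Bruhat filtrations} \label{ssec:HOrd}

For a standard Levi subgroup $L$, let $\Mod_L$ be the category of smooth $\Oc$-torsion representations $\pi$ of $L$ with $\pi[\varpi]$ admissible. Let $\Ac_L$ be the category of admissible smooth representations over $k$ if $\kappa=k$, and of admissible unitary Banach representations over $E$ if $\kappa=E$. In the second case, we put $X^t := X/X^0$ for an invariant unit ball $X^0$, and $X \mapsto X^t$ identifies $\Ac_L$ with $\Mod_L \otimes_\Oc E$.

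Emerton's functors $\HOrd{i}_P$ (\cite{Em1,Em2}) commute with inductive limits and do not depend on the Artinian ring of coefficients. If $\pi$ is divisible, then $\HOrd{i}_P(\pi[\varpi])$ surjects onto $(\HOrd{i}_P\pi)[\varpi]$. Hence they define an $\Oc$-linear $\delta$-functor $\Mod_G \to \Mod_L$, and a $\delta$-functor $\Ac_G \to \Ac_L$. The functor $\Ord_P$ is right adjoint to $\Ind_{P^-}^G$, so that $\Ord_B = \Ord_{B\cap L}\circ\Ord_P$. The functor $\HOrd{i}_B$ vanishes for $i>\dim U$. For $i=\dim U$, it is a twist of the left adjoint of $\Ind_B^G$ (\cite[§~3.6]{Em2}, \cite[§~4.2]{Ha2}).

The next result is \cite[§~2.2 and Propositions 3.3.1, 3.3.5, 3.3.7]{Ha2} for the field $\Qp$ and the Borel subgroup, after passing to the limit over the rings $\Oc/\varpi^m$. It also holds with a standard Levi subgroup in place of $G$.

\begin{theo}[Hauseux] \label{theo:Ha}
\begin{enumerate}
\item For $\sigma \in \Ac_{L_J}$, we have $\Ord_B(\Ind_{P_J^-}^G\sigma) = \Ord_{B\cap L_J}\sigma$ and an exact sequence
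\[ 0 \to \HOrd{1}_{B\cap L_J}\sigma \to \HOrd{1}_B(\Ind_{P_J^-}^G\sigma) \to \bigoplus_{\alpha\notin J}(\Ord_{B\cap L_J}\sigma)^{s_\alpha}\otimes(\eps^{-1}\circ\alpha) \to 0. \]
\item Let $\chi :T\to\Oc^\times$ be a continuous character and $M$ be a torsion $\Oc$-module. Then $\Ind_{B^-}^G(\chi\otimes M)$ has a $B$-stable filtration with graded pieces $C_x\otimes M$ for $x\in W$, where $C_x$ is the module $\Cc_c^\infty(B^-\backslash B^-xB,\Oc)$ with the action twisted by $\chi$. The Hecke action on $\mathrm{H}^i(U(\Zp),C_x\otimes M)$ is locally finite, and $\HOrd{i}_B(C_x\otimes M)$ is $(x^{-1}\cdot\chi)\otimes M$ if $i=\ell(x)$ and zero otherwise.
\end{enumerate}
\end{theo}

\subsection{Computations on the Breuil--Herzig representation} \label{ssec:BH}

For $w=(w_v)_v \in W$, we set
\[ \chi_w := \bigotimes_v \left( \psi_{v,w_v(1)} \otimes \psi_{v,w_v(2)}\eps \otimes \dots \otimes \psi_{v,w_v(n)}\eps^{n-1} \right), \qquad I_w := \Ind_{B^-}^G\chi_w. \]
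The $\chi_w$ are distinct and $\chi_{ws_\alpha}=s_\alpha\cdot\chi_w$. By genericity, $\chi_w\circ\alpha^\vee\neq1$ for all $\alpha\in\Delta$. Hence $I_w$ is absolutely irreducible, by \cite[Theorem 1.1]{AH} if $\kappa=E$ and by \cite{AHHV} if $\kappa=k$. The same holds for the induction of $\chi_w$ to a standard Levi subgroup. Theorem \ref{theo:Ha} gives
\begin{equation} \label{H1}
\Ord_B I_w=\chi_w, \qquad \HOrd{1}_B I_w=\bigoplus_{\alpha\in\Delta}\chi_{ws_\alpha}.
\end{equation}
If $X \in \Ac_L$ and $\HOrd{i}_{B \cap L}X$ is finite-dimensional, we write $h^i_w(X)$ for its generalised $\chi_w$-eigenspace. These spaces form long exact sequences.

For fixed $v$, a subset $S\subseteq\{1,\dots,n\}$ is \emph{stable} if $\rho_v$ has a subrepresentation with constituents $(\psi_j)_{j\in S}$. For $\alpha=(v,i)$, we put $S_\alpha(w):=\{w_v(1),\dots,w_v(i)\}$. Thus $W_\rho$ is the set of $w$ such that all the $S_\alpha(w)$ are stable. Stable subsets are closed under union and intersection, so they are the lower sets of a partial order, and $W_\rho$ is a product of sets of linear extensions. In particular, any two elements of $W_\rho$ are joined inside $W_\rho$ by a sequence of steps $w\mapsto ws_\alpha$.

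We recall the construction of \cite[§~3.3]{BH}. Let $w\in W$ and $J$ be orthogonal. Then $L_J$ is the product of a torus and of one copy of $\GL_2(\Qp)$ for each $\alpha\in J$, and $\Ind_{B^-\cap L_J}^{L_J}\chi_w$ is a completed tensor product accordingly. Replace its factor at each $\alpha \in J$ by the unique non-split extension which has this factor as a subobject and the corresponding factor for $ws_\alpha$ as a quotient. This defines a representation $\Ec_{w,J}$ of $L_J$. By \eqref{H1} for $L_\alpha$, we have
\begin{equation} \label{HE}
\Ord_{B\cap L_\alpha}\Ec_{w,\alpha} = \HOrd{1}_{B\cap L_\alpha}\Ec_{w,\alpha}=\chi_w.
\end{equation}
For $w\in W_\rho$, let $\Delta_w:=\{\alpha\in\Delta\mid ws_\alpha\notin W_\rho\}$ and let $\Jc_w$ be the set of orthogonal subsets of $\Delta_w$. One sets
\[ \Pi(\rho)_w := \varinjlim_{J\in\Jc_w}\Ind_{P_J^-}^G\Ec_{w,J}, \qquad \Pi(\rho)^\ord:=\bigoplus_{w\in W_\rho}\Pi(\rho)_w. \]
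The representation $\Pi(\rho)_w$ contains each $\Ind_{P_J^-}^G\Ec_{w,J}$, and its constituents are the $I_{ws_J}$ for $J\in\Jc_w$, each occurring once. Since $J$ is the set of $\alpha$ such that $S_\alpha(ws_J)$ is not stable, $\Pi(\rho)^\ord$ is multiplicity free.

\begin{prop} \label{prop:upper}
Let $w\in W_\rho$ and $u\in W$.
\begin{enumerate}
\item We have $\Ord_B\Pi(\rho)_w=\chi_w$.
\item If $u\notin W_\rho$, then $h^1_u(\Pi(\rho)_w)=0$.
\item We have $\dim_\kappa h^1_u(\Pi(\rho)^\ord)\leq\card\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (iii) follows from \eqref{H1} and multiplicity one.

Let $\beta\in\Delta_w$. We enumerate the $J\in\Jc_w$ not containing $\beta$ by increasing cardinality. For each of them in turn, we add the subrepresentation indexed by $J\cup\{\beta\}$ if this set is orthogonal, and the one indexed by $J$ otherwise. This filters $\Pi(\rho)_w$ with graded pieces of two kinds:
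\begin{itemize}
\item[(a)] $\Ind_{P_\beta^-}^G\Ec_{ws_J,\beta}$, when $J$ contains no neighbour of $\beta$;
\item[(b)] $I_{ws_J}$, when $J$ contains a neighbour of $\beta$.
\end{itemize}
By Theorem \ref{theo:Ha} (i) and \eqref{HE}, each piece has ordinary part $\chi_{ws_J}$. The characters in $\HOrd{1}_B$ of a piece (a) are $\chi_{ws_J}$ and the $\chi_{ws_Js_\gamma}$ with $\gamma\neq\beta$.

If $J_0\in\Jc_w$ is non-empty, then taking $\beta\in J_0$ shows that $\chi_{ws_{J_0}}$ does not occur in $\Ord_B\Pi(\rho)_w$. This proves (i).

For (ii), by \eqref{H1} we may assume that $x:=w^{-1}u$ equals $s_{J_0}s_\alpha$ with $J_0\in\Jc_w$ and $\alpha\in\Delta$. If $\alpha$ has a neighbour in $J_0$, let $\beta$ be one; then $s_\beta$ precedes $s_\alpha$ in every reduced word for $x$. Otherwise $x=s_{J_1}$ with $J_1$ orthogonal. In that case $J_1$ meets $\Delta_w$ because $u\notin W_\rho$, and we take $\beta\in J_1\cap\Delta_w$. In both cases $s_\beta$ occurs in $x$, so the pieces (a) have $h^1_u=0$. In both cases $x$ is not of the form $s_Js_\beta$ with $J$ containing a neighbour of $\beta$, so the pieces (b) have $h^1_u=0$.
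\end{proof}

\subsection{Constituents of other principal series} \label{ssec:other}

We use an observation which goes back to Vignéras (\cite{Vi}). Let $U'\subseteq U$ be a $T$-stable algebraic subgroup and let $z\in T$ strictly contract it. Then $\Cc_c^\infty(U',k)$ is absolutely irreducible under $U'$ and $z$. Indeed, over any extension of $k$, a non-zero function is supported on a compact open pro-$p$ subgroup. The representation it generates thus contains the characteristic function of this subgroup, which generates everything.

It follows that for any torsion $\Oc$-module $M$, the submodules of $\Cc_c^\infty(U',\Oc)\otimes M$ stable under $U'$ and $z^{\pm1}$ are the $\Cc_c^\infty(U',\Oc)\otimes M'$ with $M'\subseteq M$. Indeed, by Jacobson density and successive approximation, any endomorphism of $\Cc_c^\infty(U',\Oc)$ agrees modulo $\varpi^m$ on a given finite set with an element of the group algebra.

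\begin{prop} \label{prop:other}
Let $\chi\in\Ac_T$ be a character which is none of the $\chi_w$, and let $X$ be an irreducible subquotient of $\Ind_{B^-}^G\chi$.
\begin{enumerate}
\item We have $\Ext^1_{\Ac_G}(X,I_w)=0$ for all $w\in W$.
\item There is a standard parabolic subgroup $P=LN$ such that $\Ord_PX$ contains a character of $L$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\kappa=k$, put $X^t:=X$. If $\kappa=E$, use the unit ball induced by that of $\Ind_{B^-}^G\chi$. Then $X^t$ is a divisible subquotient of $\Ind_{B^-}^G(\chi\otimes E/\Oc)$, and $X^t[\varpi]$ is a subquotient of a mod $p$ principal series.

We prove (i). By the observation above, the Bruhat filtration induces on $X^t$ a filtration with graded pieces $C_x\otimes M_x$, where $M_x$ is a subquotient of $E/\Oc$. Theorem \ref{theo:Ha} (ii) and dévissage, which is allowed by local finiteness, show that $\HOrd{i}_BX$ is finite-dimensional with characters in $W\cdot\chi$. This orbit is disjoint from that of the $\chi_w$. Hence, if $Y$ is an extension of $X$ by $I_w$, the map $\HOrd{\dim U}_BI_w\to\HOrd{\dim U}_BY$ has a $T$-equivariant retraction. Since $I_w\cong\Ind_B^Gw_0(\chi_w)$, adjunction yields a retraction $Y\to I_w$.

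We prove (ii) for all $\chi$ and all standard Levi subgroups in place of $G$, by induction on the semisimple rank. If $\kappa=k$, then by \cite{AHHV} $X$ is a quotient of $\Ind_{P^-}^G\eta$ for some $P$ and some character $\eta$ of $L$, as required. Assume $\kappa=E$. If $X$ is finite-dimensional, then only the closed cell contributes to $X^t$, so $X$ is a character and we take $P=G$.

Otherwise, $X^t[\varpi]$ has a constituent which is a quotient of $\Ind_{P^-}^G\eta$ with $P\neq G$ and $\eta$ a mod $p$ character. This constituent contains the irreducible $B$-representation $C:=\Cc_c^\infty(N,\eta)$, since $C$ generates $\Ind_{P^-}^G\eta$. By divisibility, $C$ occurs infinitely often in $X^t$.

The coinvariants of $C$ under any root subgroup of $N$ vanish, as there is no $k$-valued Haar measure on $\Qp$. On the other hand, if $x$ is not in the Weyl group of $L$, then evaluation at $x$ is a non-zero linear form on $C_x/\varpi$ invariant under some root subgroup of $N$. Hence all occurrences of $C$ come from the open piece of the filtration by $P$-cells, namely
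\[ \Cc_c^\infty(N,\sigma), \qquad \sigma:=\Ind_{B^-\cap L}^L(\chi\otimes E/\Oc). \]
As $Z_L$ acts on $\sigma$ by scalars, the observation shows that the $P$-subrepresentation of $X^t$ cut out by this piece is $\Cc_c^\infty(N,\sigma')$ for a subquotient $\sigma'$ of $\sigma$. It has infinite length over $B$, so $\sigma'$ is not killed by a power of $\varpi$. Now $\sigma'=\Ord_P\Cc_c^\infty(N,\sigma')$ (\cite[§~4.2]{Em1}) embeds in $\Ord_PX^t$. Therefore $\Ord_PX$ contains an irreducible subquotient of $\Ind_{B^-\cap L}^L\chi$, and we conclude by induction.
\end{proof}

\section{Galois representations and ordinary parts}

Here we relate the ordinary parts of $\Pi$ to the Hecke-valued deformation of $r$. The results that we quote are gathered in §~\ref{ssec:prelim}. We describe a dense set of classical vectors in §~\ref{ssec:class}, and we interpolate their properties to the infinitesimal neighbourhoods of $\pf$ in §~\ref{ssec:interp}. Similar density arguments appear in \cite{BD} under hypotheses on the residual representation.

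\subsection{Preliminaries} \label{ssec:prelim}

After extending scalars to $\overline E$, the locally algebraic vectors of $S(E)$ form a direct sum of representations $\pi_p\otimes A_\mu$, where $\pi$ runs over automorphic representations of $\Gb$ of tame level $K^p$ and $\TT$ acts by scalars on each summand. The following theorem combines the work of many authors; see \cite[Theorem 7.2.1]{EGH}.

\begin{theo} \label{theo:Gal}
To such a $\pi$ is attached a semisimple representation $r_\pi$ of $\Gal(\overline F/F)$. Its restriction at $\tilde v$ is potentially semistable, with Hodge--Tate weights $j-1-\mu_{v,j}$ ($1\leq j\leq n$) and Frobenius-semisimplified Weil--Deligne representation $\mathrm{rec}(\pi_v\otimes|\det|^{(1-n)/2})$.
\end{theo}

By \cite{Ch}, the $r_\pi$ interpolate to a continuous determinant with values in $\TT$, whose trace we denote by $\tr$, and $\TT$ is Noetherian.

We also use Colmez's exact covariant functor $\Vb$ from $\Oc$-torsion admissible representations of $\GL_2(\Qp)$ of finite length to finite $\Oc[\Gamma]$-modules (\cite{Col}). We normalise it as in \cite[§~3.2]{Em3}, where no central character is required. Finitely generated admissible representations of $\GL_2(\Qp)$ have finite length (\cite[Theorem 2.3.8]{Em1}), so $\Vb$ extends by inductive limits to locally admissible representations. For a Banach representation $X$ with reduction of finite length, one puts $\Vb(X):=E\otimes_\Oc\Hom_\Oc(E/\Oc,\Vb(X^t))$.

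\begin{theo} \label{theo:V}
For the group $\GL_2(\Qp)$, the following hold.
\begin{enumerate}
\item For a finite-dimensional (unitary) representation $\delta$ of the diagonal torus over $\kappa$, $\Vb(\Ind_{B^-}^{\GL_2(\Qp)}\delta)$ is naturally isomorphic to the restriction of $\delta$ to the first coordinate.
\item If $\psi'\psi^{-1}\notin\{1,\eps^{\pm1}\}$, then $\Vb$ takes the non-split extension of $\Ind(\psi'\otimes\psi\eps)$ by $\Ind(\psi\otimes\psi'\eps)$ to a non-split extension of $\psi'$ by $\psi$.
\item Let $\mu_1>\mu_2$ and let $\sigma$ be a smooth representation generated by a spherical eigenvector with Hecke polynomial $H$. Let $\rho'$ be crystalline with Hodge--Tate weights $-\mu_1,1-\mu_2$ and Frobenius polynomial $H$. If $X$ is an admissible unitary Banach representation containing $A_\mu\otimes\sigma$ as a dense subspace, then its reduction has finite length and $\Vb(X)$ is a subquotient of $\rho'$.
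\end{enumerate}
\end{theo}

For (i) and (ii), see \cite[Chapter VII]{Col}, \cite[§~3]{Em3} and \cite{CD}. Assertion (iii) follows from the description of universal unitary completions in \cite{BB,Pa1} when $\rho'$ is irreducible, and in \cite[§~2.2]{BE} when $\rho'$ is reducible.

\subsection{Classical vectors} \label{ssec:class}

Let $P=LN$ be a standard parabolic subgroup. At each $v$, it divides $\{1,\dots,n\}$ into consecutive \emph{blocks}. The representation $S(E/\Oc)$ is injective over $G_0$, so its $N(\Zp)$-invariants are injective over $L_0$. The Fitting decomposition for the Hecke action makes $\Ord_PS(E/\Oc)$ a direct summand of these invariants. Thus $\Ord_PS(E/\Oc)$ is admissible and injective over $L_0$. In particular it is divisible, $\Ord_PS(E)$ is a direct summand of a finite sum of copies of $\Cc(L_0,E)$, and
\begin{equation} \label{acyclic}
\HOrd{1}_{B\cap L}(\Ord_P\Pi)=0.
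\end{equation}

For a dominant weight $\mu$ of $G$, we put $H_\mu:=\Hom_{L_0}(A_\mu^N,\Ord_PS(E))$. This finite-dimensional space has commuting actions of $\TT$ and of the spherical Hecke algebra of $L$.

\begin{lemm} \label{lemm:dense}
The images of the elements of the $H_\mu$ span a dense subspace of $\Ord_PS(E)$. If $P=P_\alpha$, the weights with $\langle\mu,\alpha^\vee\rangle>0$ suffice.
\end{lemm}

\begin{proof}
It is enough to treat $\Cc(L_0,E)$, in which the matrix coefficients of algebraic representations of $L$ are dense. Put $e:=(p-1)p^m$ with $m \to \infty$. The $e$-th power of an algebraic character of $L$ tends uniformly to $1$ on $L_0$, and twisting by such a power makes any given highest weight of $L$ dominant for $G$. For the last assertion, let $(x,y)$ be the first row of an element of $\GL_2(\Zp)$. Then $x^e+y^e-x^ey^e$ is a sum of matrix coefficients of non-trivial symmetric powers, and it tends uniformly to $1$.
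\end{proof}

\begin{prop} \label{prop:class}
The space $H_\mu\otimes\overline E$ has a basis of eigenvectors for both Hecke algebras. The $\TT$-eigenvalues of each one come from an automorphic representation $\pi$, and the restriction of $r_\pi$ at $\tilde v$ has an increasing filtration indexed by the blocks with the following property. If $\rho'$ is the graded piece of the block $\{a+1,\dots,a+m\}$, then $\rho'\otimes\eps^a$ is crystalline with Hodge--Tate weights $l-1-\mu_{a+l}$ ($1\leq l\leq m$), and its Frobenius polynomial is the Hecke polynomial of the eigenvector for this block.
\end{prop}

\begin{proof}
Write the locally $A_\mu^N$-algebraic vectors of $\Ord_PS(E)$ as $A_\mu^N\otimes\sigma$ with $\sigma$ smooth, so that $H_\mu=\sigma^{L_0}$. The $P^-$-equivariant projection $A_\mu\to A_\mu^N$ and adjunction give a map
\[ A_\mu\otimes(\Ind_{P^-}^G\sigma)^\infty\to\Ind_{P^-}^G\Ord_PS(E)\to S(E). \]
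For every non-zero $\sigma'\subseteq\sigma$, it is non-zero on $A_\mu\otimes(\Ind_{P^-}^G\sigma')^\infty$, as one sees on the functions supported on $P^-N(\Zp)$ and constant on $N(\Zp)$. By smooth second adjointness, $\sigma\otimes\overline E$ therefore embeds $\TT$-equivariantly in a direct sum of twisted Jacquet modules $(\pi_p)_N\otimes\delta_P^{-1}$.

Consider a summand onto which $H_\mu$ has non-zero projection, and let $\sigma_\pi$ be the image of $\sigma \otimes \overline E$ in it. The cuspidal support of $\pi_p$ is unramified, so $r_\pi$ is semistable at $\tilde v$, with weights $h_1<\dots<h_n$ given by Theorem \ref{theo:Gal}. The cuspidal support of a constituent of $\sigma_\pi$ distributes the Frobenius eigenvalues among the blocks. Since $Z_L$ acts unitarily on $A_\mu^N\otimes\sigma$, the sum of the slopes in each block is the sum of the $h_j$ in that block.

The Newton polygon lies above the Hodge polygon. So if a block ends at $j<n$, the eigenvalues in the blocks up to $j$ have slopes at most $h_j$, and the others have slopes at least $h_{j+1}$. In particular, the distribution is unique. The subspace of slopes at most $h_j$ is stable under Frobenius and monodromy, and it is weakly admissible with weights $h_1,\dots,h_j$. This gives the filtration, with the asserted weights and Frobenius polynomials.

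Now $\pi_v$ is a subquotient of the induction of the twisted Steinberg representations attached to the segments of its Langlands parameter. In the geometric lemma for this induction, at most one term has the above distribution. It is induced from the twisted Steinberg representations attached to the intersections of the segments with the blocks. Since $\sigma_\pi^{L_0}\neq0$, all these intersections have at most one element. Hence $\dim\sigma_\pi^{L_0}=1$, which gives semisimplicity, and the monodromy vanishes on each graded piece.
\end{proof}

\begin{prop} \label{prop:nochar}
If $P\neq B$, then $\Ord_P\Pi[\pf]$ contains no character of $L$.
\end{prop}

\begin{proof}
Suppose that it contains one. Choose a block $\{a+1,\dots,a+m\}$ with $m\geq2$, on which this character is $\eta\circ\det$. Put $L_1:=L^{\mathrm{der}}(\Zp)$. The Pontryagin dual $D$ of $(\Ord_PS(E/\Oc))^{L_1}$ is finite projective over $\Lambda:=\Oc[[L_0/L_1]]$. For $1\leq l\leq m$, let $t_l$ be the operator of the double coset under $L_1$ of the diagonal matrix with entries $p$ at $a+1,\dots,a+l$ and $1$ elsewhere.

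As in Lemma \ref{lemm:dense}, an identity between these operators and elements of $\TT$ and $\Lambda$ can be checked on the eigenvectors of Proposition \ref{prop:class} for which $\dim A_\mu^N=1$. So they generate a commutative finite $\Lambda$-algebra, of which our character defines a $\kappa$-point. At this point, $t_l$ equals $\eta(p)^l$ times the number of $l$-planes in $\mathbb{F}_p^m$, which is a $p$-adic unit. Let $A$ be the local factor containing this point. By Hensel's lemma, there are unique $u_1,\dots,u_m\in A^\times$ such that
\[ t_l=p^{-l(l-1)/2}\,e_l(u_1,pu_2,\dots,p^{m-1}u_m) \qquad (1\leq l\leq m). \]
Here $e_l$ is the elementary symmetric function, and the right-hand side is an integral polynomial congruent to $u_1\cdots u_l$ modulo $p$.

Let $\theta_l:\Qp^\times\to A^\times$ send $p$ to $u_l$ and restrict on $\Zp^\times$ to the action of the factor of $L_0/L_1$ given by the determinant of the block. At a classical point of $A$, the Newton and Hodge polygons of the graded piece of this block coincide, and its constituents are the $\theta_l\eps^{1-a-l}$. Hence, for every $g\in\Oc[\Wc]$, the element $(\theta_l\eps^{1-a-l})(g)$ of $A$ is a root of the characteristic polynomial of $g$. At our point, the $q$-binomial theorem gives $u_l=\eta(p)$, so $\theta_l=\eta$ for all $l$. By linear independence of characters, both $\eta\eps^{-a}$ and $\eta\eps^{-a-1}$ occur in $\rho_v$. This contradicts genericity.
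\end{proof}

\subsection{Interpolation} \label{ssec:interp}

Let $R$ be the completion of $\TT\otimes_\Oc\kappa$ at $\pf$. It acts on $\Pi[\pf^\nu]$ for all $\nu\geq1$. Since $r$ is absolutely irreducible, the determinant comes from a deformation $r_R$ of $r$ to $R$, whose image spans $\mathrm{M}_n(R)$ (\cite[Theorem 2.22]{Ch}).

For each $v$, let $\rho_R$ be the restriction of $r_R$ at $\tilde v$. Choose $\tau\in\Oc[\Wc]$ such that the $\psi_j(\tau)$ are distinct. Choose a basis in which $\rho_R(\tau)$ is diagonal, with entries $\lambda_j$ lifting $\psi_j(\tau)$. For $w\in W$ and $\alpha=(v,i)$, we define an ideal of $R$ by
\[ \af_{w,\alpha}:=\left(\rho_R(g)_{lj} \mid g\in\Wc,\ j\in S_\alpha(w),\ l\notin S_\alpha(w)\right). \]
It is proper if and only if $S_\alpha(w)$ is stable.

Let $\Cc_{w,\alpha}\subset\Ac_{L_\alpha}$ be the category of objects of finite length whose constituents are the inductions of $\chi_w$ and $\chi_{ws_\alpha}$ to $L_\alpha$. Let $\Xf_{w,\alpha}$ be the directed set of the $\TT$-stable subrepresentations of $\Ord_{P_\alpha}\Pi$ which belong to $\Cc_{w,\alpha}$ and are killed by a power of $\pf$. We write $\Vb_\alpha$ for the functor $\Vb\otimes\eps^{1-i}$ with respect to the factor $\GL_2(\Qp)$ of $L_\alpha$. Modulo $\sum_{\beta\neq\alpha}\af_{w,\beta}$, the representation $\rho_R$ has a subquotient $\rho_{w,\alpha}$ of rank $2$, with basis indexed by $w(i)$ and $w(i+1)$.

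\begin{prop} \label{prop:interp}
\begin{enumerate}
\item The space $\Ord_B\Pi[\pf^\nu]$ is finite-dimensional, and it is the direct sum of the $h^0_w(\Pi[\pf^\nu])$ for $w\in W_\rho$. Each $\af_{w,\alpha}$ kills $h^0_w(\Pi[\pf^\nu])$, and $T$ acts on $h^0_w(\Pi[\pf])$ by $\chi_w$.
\item Let $X\in\Xf_{w,\alpha}$. Then $\af_{w,\beta}$ kills $X$ for all $\beta\neq\alpha$. With $t:=\tr\rho_{w,\alpha}$, we have on $\Vb_\alpha(X)$
\begin{equation} \label{CH}
gg'+g'g-t(g)g'-t(g')g+t(g)t(g')-t(gg')=0 \qquad (g,g'\in R[\Wc]).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ be $B$ or $P_\alpha$, and fix a place $v$. For a block $\{j\}$ of size one, let $\Psi_j$ be the character of $\Wc$ given by $\eps^{1-j}$ times the action of the $j$-th coordinate of $T$ on $\Ord_PS(E/\Oc)$. For the block of size two, if there is one at $v$, put $\tilde t:=\tr-\sum_j\Psi_j$. To $g\in\Oc[\Wc]$ and to a block we attach the polynomial
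\[ Z-\Psi_j(g) \qquad\text{or}\qquad Z^2-\tilde t(g)Z+\tfrac12\left(\tilde t(g)^2-\tilde t(g^2)\right). \]
For $g=\tau$ and $j$ the end of a block, let $Q_{\leq j}$ and $Q_{>j}$ be the products of these polynomials over the blocks up to $j$ and after $j$. If $\{j\}$ is a block, let $Q_{\neq j}$ be the product over the other blocks.

We claim that the following hold in $\End(\Ord_PS(E/\Oc))$, for $g\in\Oc[\Wc]$ and $h\in\Gal(\overline F/F)$:
\begin{itemize}
\item[(a)] the characteristic polynomial of $g$ is the product of its block polynomials;
\item[(b)] $\tr(h\,Q_{\leq j}(\tau)\,g\,Q_{>j}(\tau))=0$;
\item[(c)] $\tr(Q_{\neq j}(\tau)g)=Q_{\neq j}(\Psi_j(\tau))\Psi_j(g)$.
\end{itemize}
On an eigenvector as in Proposition \ref{prop:class}, $\Psi_j$ and $\tilde t$ are the traces of the graded pieces of $r_\pi$, so the identities hold there. They hold everywhere by Lemma \ref{lemm:dense} and divisibility. In particular, they hold on $\Ord_P\Pi$ for both values of $\kappa$.

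Take $P=B$. By (a), every element of $T$ is algebraic over $\kappa$ on $\Ord_B\Pi[\pf^\nu]$. By admissibility, this space is finite-dimensional. By (a) again, its characters are among the $\chi_w$.

Now let $X$ be $h^0_w(\Pi[\pf^\nu])$ if $P=B$, and an element of $\Xf_{w,\alpha}$ if $P=P_\alpha$. The algebra $R_X\subseteq\End X$ generated by $R$ and $Z_L$ is Artinian local. By (a) and Hensel's lemma, the polynomial of $\tau$ for a block is $\prod(Z-\lambda_{w(j)})$ in $R_X[Z]$, the product being over $j$ in the block. Since the image of $r_R$ spans $\mathrm{M}_n(R)$, (b) gives
\[ Q_{\leq j}(\rho_R(\tau))\,\rho_R(g)\,Q_{>j}(\rho_R(\tau))=0 \]
in $\mathrm{M}_n(R_X)$. This says that $\af_{w,(v,j)}$ kills $X$. Likewise, (c) says that $\Psi_j(g)=\rho_R(g)_{w(j),w(j)}$ in $R_X$. This proves (i), the first assertion of (ii), and the equality $\tilde t=t$ in $R_X$.

It remains to prove \eqref{CH}. The representation $\Ord_{P_\alpha}S(E/\Oc)$ of $\GL_2(\Qp)$ is locally admissible. Take an eigenvector in $H_\mu$ with $\langle\mu,\alpha^\vee\rangle>0$, after a finite extension of scalars, and let $Y$ be the closed subrepresentation that it generates. Then $Z_L$ acts on $Y$ by a character, so $Y$ is admissible for $\GL_2(\Qp)$. By Proposition \ref{prop:class} and Theorem \ref{theo:V} (iii), $\Vb_\alpha(Y)$ is a subquotient of a two-dimensional representation with trace $\tilde t$. So \eqref{CH}, which is the polarised Cayley--Hamilton identity, holds on $\Vb_\alpha(Y^t)$ with $\tilde t$ in place of $t$ and $g,g'\in\Wc$. By Lemma \ref{lemm:dense}, the images of the $Y^t$ span $\Ord_{P_\alpha}S(E/\Oc)$. By exactness, the identity holds on $\Vb_\alpha(\Ord_{P_\alpha}S(E/\Oc))$, hence on $\Vb_\alpha(X)$. It extends to $R[\Wc]$ by bilinearity.
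\end{proof}

\begin{prop} \label{prop:efface}
\begin{enumerate}
\item The space $\HOrd{1}_B\Pi[\pf]$ is finite-dimensional, and $h^1_w(\Pi[\pf])=0$ for $w\notin W_\rho$.
\item Every $X\in\Xf_{w,\alpha}$ is contained in some $X'\in\Xf_{w,\alpha}$ such that the map $\HOrd{1}_{B\cap L_\alpha}X\to\HOrd{1}_{B\cap L_\alpha}X'$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\Sigma,X)$ be $(\Pi,\Pi[\pf])$ in case (i) and $(\Ord_{P_\alpha}\Pi,X)$ in case (ii). We omit the Borel subgroup from the notation. By \eqref{acyclic}, the boundary map $\Ord(\Sigma/X)\to\HOrd{1}X$ is surjective, and its target is killed by a power of $\pf$. The dual of its source is finitely generated over the Iwasawa algebra of $T_0$, which is commutative and Noetherian. By the Artin--Rees lemma, $\delta:=\Ord(\Sigma/X)[\pf^\nu]$ surjects onto $\HOrd{1}X$ for $\nu$ large.

In case (i), generators of $\pf$ embed $\Pi/\Pi[\pf]$ in a finite sum of copies of $\Pi$. So $\delta$ embeds in a finite sum of copies of $\Ord_B\Pi[\pf^\nu]$, and we apply Proposition \ref{prop:interp} (i).

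In case (ii), $\HOrd{1}X$ is finite-dimensional with characters $\chi_w$ and $\chi_{ws_\alpha}$. The kernel of $\delta\to\HOrd{1}X$ is a subquotient of some $\Ord_B\Pi[\pf^{\nu'}]$, so $\delta$ is finite-dimensional. Let $\delta'$ be the sum of its generalised eigenspaces for these two characters. We define $X'/X$ to be the image of $\Ind_{B^-\cap L_\alpha}^{L_\alpha}\delta'$ in $\Sigma/X$. Then $X'\in\Xf_{w,\alpha}$, and $\Ord(X'/X)$ surjects onto $\HOrd{1}X$.
\end{proof}

\section{Application to Hecke eigenspaces}

We now prove the results of the introduction. The case of a Levi subgroup of semisimple rank one occupies §~\ref{ssec:rank1}. In §~\ref{ssec:main}, we combine it with the upper bound of §~\ref{ssec:BH}.

\subsection{Levi subgroups of semisimple rank one} \label{ssec:rank1}

We fix $u\in W_\rho$ and $\alpha=(v,i)$. We put $u':=us_\alpha$, $L:=L_\alpha$, $\Cc:=\Cc_{u,\alpha}$ and $\Xf:=\Xf_{u,\alpha}$. The functors $\Ind$ and $\HOrd{j}$ are relative to $L$ and its Borel subgroups. Let $I:=\Ind\chi_u$ and $I':=\Ind\chi_{u'}$. Then $\Vb_\alpha(I)$ is $\psi:=\psi_{u(i)}$ and $\Vb_\alpha(I')$ is $\psi':=\psi_{u(i+1)}$. An object is \emph{of type} $I$ (or of type $\psi$, etc.) if all its constituents are isomorphic to $I$.

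We have $\Ord I=\chi_u$, $\HOrd{1}I=\chi_{u'} \neq \chi_u$ and $\HOrd{2}=0$. Hence $\Ord$ and $\HOrd{1}$ are exact and faithful on objects of type $I$, and such an object $X$ is isomorphic to $\Ind\Ord X$. The same holds for $I'$.

\begin{lemm} \label{lemm:dict}
Let $X\in\Cc$. The largest subrepresentation of $\Vb_\alpha(X)$ of type $\psi$ is naturally isomorphic to $h^0_u(X)$. The largest quotient of $\Vb_\alpha(X)$ of type $\psi$ is the image under $\Vb_\alpha$ of the largest quotient of $X$ of type $I$. The same holds for $\psi'$, $u'$ and $I'$.
\end{lemm}

\begin{proof}
View $\Vb_\alpha$ as an exact functor to representations of $\Gamma\times Z_L$. It is bijective on $\Hom$ between simple objects of $\Cc$. It is injective on $\Ext^1$ between distinct simple objects by Theorem \ref{theo:V} (ii). It is injective on self-extensions by Theorem \ref{theo:V} (i), because these are induced and $T$ is generated by $Z_L$ and its $i$-th coordinate. By induction on lengths and the five lemma, it is fully faithful on $\Cc$.

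Let $X_1\subseteq X$ be the largest subobject of type $I$. Then $\Hom(I,X/X_1)=0$, so $X_1=\Ind h^0_u(X)$ and $\Vb_\alpha(X_1)\cong h^0_u(X)$. Since $I$ and $I'$ have the same central character, full faithfulness shows that $\Vb_\alpha(X/X_1)$ does not contain $\psi$. Quotients are treated dually.
\end{proof}

Define $e:=(\tau-\lambda_{u(i+1)})/(\lambda_{u(i)}-\lambda_{u(i+1)})$ and $e':=1-e$ in $R[\Wc]$. By genericity and the local Euler characteristic formula, there is a unique non-split extension of $\psi$ by $\psi'$, and a unique one of $\psi'$ by $\psi$. We choose $g,g'\in\Wc$ such that
\[ \cb:=e'ge \qquad\text{and}\qquad \bb:=eg'e' \]
are non-zero on the first and on the second respectively. The corresponding matrix entries are
\[ c:=\rho_R(g)_{u(i+1),u(i)}\in\af_{u,\alpha}, \qquad b:=\rho_R(g')_{u(i),u(i+1)}\in\af_{u',\alpha}. \]

\begin{lemm} \label{lemm:GMA}
Let $X\in\Xf$. On $\Vb_\alpha(X)$, the elements $e$ and $e'$ are orthogonal idempotents, and
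\[ \bb\cb=bc\,e, \qquad \cb\bb=bc\,e', \qquad e'R[\Wc]e=R\cb, \qquad eR[\Wc]e'=R\bb. \]
\end{lemm}

\begin{proof}
We follow \cite[§~1.5]{BC}. Assume that $\pf^\nu X=0$ and put $R':=R/(\pf^\nu+\sum_{\beta\neq\alpha}\af_{u,\beta})$. Let $A$ be the image of $R[\Wc]$ in $\mathrm{M}_2(R')\times\End\Vb_\alpha(X)$, acting on the first factor through $\rho_{u,\alpha}$. The identity \eqref{CH} holds in $A$. Applied to $(\tau,\tau)$, it shows that $e$ is idempotent. Applied to $(a,e')$ with $a\in eAe$, it gives $a=t(a)e$, and similarly for $e'Ae'$. This proves the first two formulas.

Let $f:e'Ae\to\kappa$ be a non-zero $R$-linear form. Since $\rho_{u,\alpha}$ is reducible modulo $\pf$, the map
\[ a\mapsto\begin{pmatrix}t(eae)\bmod\pf&0\\ f(e'ae)&t(e'ae')\bmod\pf\end{pmatrix} \]
is an algebra homomorphism. It defines a continuous extension of $\psi$ by $\psi'$, which is non-split because the image of $e$ is not stable. Hence $f(\cb)\neq0$. By Nakayama's lemma, $\cb$ generates $e'Ae$. The argument for $\bb$ is symmetric.
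\end{proof}

Consequently, for a $\TT$-stable subquotient $X$ of an element of $\Xf$, the largest subrepresentation of $\Vb_\alpha(X)$ of type $\psi$ is the kernel of $\cb:e\Vb_\alpha(X)\to e'\Vb_\alpha(X)$. Its largest quotient of type $\psi'$ is the cokernel of this map. We set
\[ M:=\varinjlim_{X\in\Xf}e\Vb_\alpha(X), \qquad M':=\varinjlim_{X\in\Xf}e'\Vb_\alpha(X), \]
and we consider the $R$-linear maps $\cb:M\to M'$ and $\bb:M'\to M$.

\begin{lemm} \label{lemm:surj}
The maps $\bb$ and $\cb$ are surjective, and there are $R$-linear isomorphisms
\[ \ker\cb\cong\varinjlim_\nu h^0_u(\Pi[\pf^\nu]), \qquad \ker\bb\cong\varinjlim_\nu h^0_{u'}(\Pi[\pf^\nu]). \]
\end{lemm}

\begin{proof}
We treat $\cb$; the other case is symmetric. By Lemma \ref{lemm:dict}, $\ker\cb=\varinjlim_Xh^0_u(X)$. The image of $\Ind h^0_u(\Pi[\pf^\nu])$ in $\Ord_{P_\alpha}\Pi$ belongs to $\Xf$, which gives the isomorphism.

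Let $X\in\Xf$ and choose $X'$ as in Proposition \ref{prop:efface} (ii). Let $Q'$ be the largest quotient of $X'$ of type $I'$, and $Q\subseteq Q'$ be the image of $X$. In
\[ \HOrd{1}X\to\HOrd{1}Q\to\HOrd{1}Q', \]
the first map is surjective because $\HOrd{2}=0$, and the second is injective by exactness on objects of type $I'$. The composite factors through the zero map $\HOrd{1}X\to\HOrd{1}X'$. Hence $Q=0$. By Lemma \ref{lemm:dict}, this means that $e'\Vb_\alpha(X)\subseteq\cb(e\Vb_\alpha(X'))$.
\end{proof}

\begin{prop} \label{prop:rank1}
There is an $R$-linear isomorphism $\varphi:M'\to M$ such that $\varphi\cb=c$ and $\varphi^{-1}\bb=b$.
\end{prop}

\begin{proof}
By Lemma \ref{lemm:surj} and Proposition \ref{prop:interp} (i), $c$ kills $\ker\cb$ and $b$ kills $\ker\bb$. Since $\cb$ and $\bb$ are surjective, there are $R$-linear maps $\varphi:M'\to M$ and $\varphi':M\to M'$ with $\varphi\cb=c$ and $\varphi'\bb=b$. On $M$, we get
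\[ \varphi\varphi'\,\bb\cb=\varphi\,b\,\cb=bc=\bb\cb. \]
As $\bb\cb$ is surjective, $\varphi\varphi'=1$. By symmetry, $\varphi'\varphi=1$.
\end{proof}

For $w\in W$, we put $d_w:=\dim_\kappa h^0_w(\Pi[\pf])$.

\begin{coro} \label{coro:rank1}
\begin{enumerate}
\item If $u'\in W_\rho$, then $d_{u'}=d_u$.
\item There is a largest $X\in\Xf$ killed by $\pf$. The cokernel of $\Ind\Ord X\to X$ is zero if $u'\in W_\rho$, and of type $I'$ otherwise.
\item There exists $Y\in\Xf$ containing $X$ such that the image of the map $h^0_u(Y/X)\to h^0_u(Y)$ induced by $c:Y/X\to Y$ contains $h^0_u(\Pi[\pf])$.
\end{enumerate}
\end{coro}

\begin{proof}
We have $\ker\cb=M[c]$ and $\ker\bb=M'[b]$. Since $u\in W_\rho$, we have $c\in\pf R$, so $M[\pf]=h^0_u(\Pi[\pf])$. Thus $M[\pf]$ and $M'[\pf]$ both have dimension $d_u$. If $u'\in W_\rho$, then $b\in\pf R$ and $M'[\pf]=h^0_{u'}(\Pi[\pf])$. This gives (i).

An element of $\Xf$ killed by $\pf$ has length at most $2d_u$, so there is a largest one $X$, and $\Vb_\alpha(X)=M[\pf]\oplus M'[\pf]$. Each of $I$ and $I'$ occurs $d_u$ times in $X$. They occur $d_u$ and $d_{u'}$ times in the subobject $\Ind\Ord X$. This gives (ii).

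Let $y_0\in M[\pf]$. Since $c=\varphi\cb$ is surjective on $M$, we have $y_0=cy$ with $y\in e\Vb_\alpha(Y)$ for some $Y\in\Xf$ containing $X$. Then $\cb y=\varphi^{-1}(y_0)$ lies in $M'[\pf]\subseteq\Vb_\alpha(X)$. By Lemma \ref{lemm:dict}, the class of $y$ defines an element of $h^0_u(Y/X)$, which $c$ maps to $y_0$. Doing this for a basis of $M[\pf]$ gives (iii).
\end{proof}

\subsection{The principal series part of a Hecke eigenspace} \label{ssec:main}

\begin{theo} \label{theo:comp}
There is an integer $d\geq0$ such that $\Ord_B\Pi[\pf]\cong\bigoplus_{w\in W_\rho}\chi_w^{\oplus d}$.
\end{theo}

\begin{proof}
Combine Proposition \ref{prop:interp} (i), Corollary \ref{coro:rank1} (i), and the fact that $W_\rho$ is connected by the steps $w\mapsto ws_\alpha$.
\end{proof}

\begin{theo} \label{theo:main}
With this integer $d$, we have $\Pi[\pf]^\ord\cong(\Pi(\rho)^\ord)^{\oplus d}$.
\end{theo}

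\begin{proof}
We first construct an embedding. Let $u\notin W_\rho$. By Propositions \ref{prop:interp} (i) and \ref{prop:efface} (i), $h^0_u(\Pi[\pf])=h^1_u(\Pi[\pf])=0$. So an extension $Y$ of $I_u$ by $\Pi[\pf]$ satisfies $h^0_u(Y)=h^0_u(I_u)$, and it splits by adjunction. For $w\in W_\rho$, all constituents of $\Pi(\rho)_w/I_w$ are of this form. Hence every map $I_w\to\Pi[\pf]$ extends to $\Pi(\rho)_w$. By Theorem \ref{theo:comp} and Proposition \ref{prop:upper} (i), we obtain a map
\[ V:=(\Pi(\rho)^\ord)^{\oplus d}\to\Pi[\pf] \]
which is an isomorphism on $\Ord_B$. It is injective, because each constituent of $V$ has non-zero ordinary part.

Next, we prove that $\Ord_B(\Pi[\pf]/V)=0$. This space embeds in $\HOrd{1}_BV$. By Proposition \ref{prop:upper} (ii), only the $\chi_u$ with $u\in W_\rho$ can occur in it. Fix such a $u$. For each $\alpha\in\Delta$, let $c_\alpha$, $X_\alpha$ and $Y_\alpha$ be as in Corollary \ref{coro:rank1}. Choose $\nu \geq 1$ such that $\pf^\nu$ kills all the $Y_\alpha$, and put $\Pi':=\Pi[\pf^\nu]$. The elements $c_\beta$ kill $\Pi[\pf]$, so they define maps $\Pi'/V\to\Pi'$ and
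\[ \Phi:=(c_\beta)_{\beta\in\Delta}:h^0_u(\Pi'/V)\to\bigoplus_{\beta\in\Delta}h^0_u(\Pi'). \]

Adjunction gives $R$-linear maps $\Ind_{P_\alpha^-}^GY_\alpha\to\Pi'$. They send $\Ind_{P_\alpha^-}^GX_\alpha$ into $V$. Indeed, the subrepresentation induced from $\Ord_{B\cap L_\alpha}X_\alpha$ lands in $V$, since $\Ord_BV=\Ord_B\Pi[\pf]$. By Corollary \ref{coro:rank1} (ii), the quotient has only constituents $I_w$ with $w\notin W_\rho$, and these do not embed in $\Pi[\pf]/V$. We thus obtain maps
\[ h^0_u(Y_\alpha/X_\alpha)\to h^0_u(\Pi'/V). \]
For $\beta\neq\alpha$, the element $c_\beta\in\af_{u,\beta}$ kills $Y_\alpha$ by Proposition \ref{prop:interp} (ii). So, by Corollary \ref{coro:rank1} (iii), the image of $\Phi$ contains $h^0_u(\Pi[\pf])$ placed in the summand $\alpha$. Therefore $\Phi$ has rank at least $d\card\Delta$.

On the other hand, $\Phi$ kills the image of $h^0_u(\Pi')$ by Proposition \ref{prop:interp} (i). The quotient of $h^0_u(\Pi'/V)$ by this image embeds in $h^1_u(V)$, which has dimension at most $d\card\Delta$ by Proposition \ref{prop:upper} (iii). Hence $\ker\Phi$ is exactly the image of $h^0_u(\Pi')$.

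Now let $z\in h^0_u(\Pi[\pf]/V)$. Since the $c_\beta$ kill $\Pi[\pf]$, we have $\Phi(z)=0$, so $z$ lifts to $\tilde z\in h^0_u(\Pi')$. The image of $\tilde z$ in $\Ord_B(\Pi'/\Pi[\pf])$ is zero. Thus $\tilde z$ lies in $h^0_u(\Pi[\pf])=h^0_u(V)$, and $z=0$. This proves that $\Ord_B(\Pi[\pf]/V)=0$.

Finally, suppose that $\Pi[\pf]^\ord\neq V$. Then $\Pi[\pf]/V$ contains an irreducible subquotient $X$ of some $\Ind_{B^-}^G\chi$, and $\Ord_BX=0$. In particular, $\chi$ is none of the $\chi_w$. By Proposition \ref{prop:other} (i), $\Ext^1_{\Ac_G}(X,V)=0$, so $X$ embeds in $\Pi[\pf]$. By Proposition \ref{prop:other} (ii), $\Ord_P\Pi[\pf]$ contains a character of $L$ for some $P\neq B$. This contradicts Proposition \ref{prop:nochar}.
\end{proof}

\begin{coro} \label{coro:main}
Conjecture \ref{conj} holds if and only if $\Ord_B\Pi[\pf]\neq0$. This is the case if $\kappa=E$ and $r=r_\pi$ for an automorphic representation $\pi$ of tame level $K^p$.
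\end{coro}

\begin{proof}
The first assertion follows from Theorems \ref{theo:comp} and \ref{theo:main}. Assume that $r=r_\pi$ and that $\pi_p\otimes A_\mu$ occurs in $S(E)\otimes\overline E$. Let $w$ order the $\psi_{v,j}$ by increasing Hodge--Tate weights. By Theorem \ref{theo:Gal}, $\chi_w=\mu\sigma$ with $\sigma$ a smooth character, and $\pi_p$ is a subquotient of $(\Ind_{B^-}^G\sigma)^\infty$.

A de Rham character of $\Gamma$ whose Weil--Deligne representation is $|\cdot|$ equals $\eps$. So genericity and the Bernstein--Zelevinsky criterion show that $(\Ind_{B^-}^G\sigma)^\infty$ is irreducible, hence equal to $\pi_p$. Let $f\in\pi_p$ be supported on $B^-U(\Zp)$ and equal to $1$ on $U(\Zp)$. The tensor product of $f$ with a highest weight vector of $A_\mu$ is fixed by $U(\Zp)$, and it is an eigenvector for the Hecke action with the unitary character $\chi_w$. Hence $\Ord_B\Pi[\pf]\neq0$.
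\end{proof}

\end{document}
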